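# Generic failure of the Monge ansatz for the Coulomb cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** For three electrons in any dimension $d\ge2$, we prove that the densities admitting an optimal transport map for the Coulomb cost form a nowhere dense set. For every $N\ge3$, maps fail to exist on a nonempty open set of densities, and the closure of this set contains every strictly correlated density. We also show that spherical symmetry does not guarantee an optimal map. However, for radial densities in dimension $d\ge3$, an optimal cyclic map exists whenever some optimal plan never aligns two electrons with the centre.

## 1. Introduction

Let $d\ge2$ and $N\ge3$. Let $\mathcal P$ be the set of probability densities on $\mathbb R^d$, with the $L^1$ distance. The strong-interaction limit of density functional theory is the problem [BDG, CFK]
$$\min_{\gamma\in\Pi(\rho)}\int C\,d\gamma,\qquad C(x)=\sum_{i<j}\frac1{|x_i-x_j|},$$
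where $\Pi(\rho)$ is the set of probability measures on $(\mathbb R^d)^N$ with all marginals equal to $\rho$.

The *Monge ansatz*, or ansatz of strictly correlated electrons [SGS], asserts that some optimal plan is a *Monge plan* $(\mathrm{id},T_2,\dots,T_N)_\#\rho$ with Borel maps $T_i$. Write
$$\mathcal M_N=\{\rho\in\mathcal P:\text{ some optimal plan is a Monge plan}\},\qquad \mathcal O_N=\mathcal P\setminus\overline{\mathcal M_N}.$$
The infimum over maps, and even over cyclic maps, equals the minimum over plans [CD]. So $\rho\notin\mathcal M_N$ means that Monge's problem has no minimizer.

### Previous results

The ansatz holds for $N=2$ [CFK] and for $d=1$ [CDD]. The general case was open until September 2026, when OpenAI [O] proved that $\mathcal M_3\ne\mathcal P$, adapting a mechanism of Gerolin, Kausamo and Rajala [GKR]. That density has five components, tied together by exact push-forward identities. The result leaves open whether the failure is stable, whether it is typical, and whether it occurs for $N\ge4$ or for radial densities.

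For radial densities, Pass [P2] found optimal plans that are not Monge plans, which does not exclude others that are. Colombo and Stra [CS] showed that the maps conjectured in [SGS] are not always optimal. Further examples and numerical evidence are in [S+, BDK]. These results exclude particular maps only.

### New results

**Theorem A.** *For every $d\ge2$, the set $\mathcal M_3$ is nowhere dense in $\mathcal P$. More precisely, for every $\rho\in\mathcal P$ and $\eta>0$ there is $\tilde\rho\in\mathcal O_3$ with*
$$\|\tilde\rho-\rho\|_1<\eta,\qquad \tilde\rho\le(1+\eta)\rho+\eta .$$

The pointwise bound shows that the same conclusion holds in $L^1\cap L^p$ for every $p<\infty$. This includes the space $L^1\cap L^3$ used in density functional theory.

Call $\rho$ *diffuse* if some optimal plan has a two-particle marginal that is not singular with respect to Lebesgue measure on $\mathbb R^{2d}$. Call $\rho$ *strictly correlated* if it belongs to $\mathcal M_N$ and is not diffuse.

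**Theorem B.** *Let $d\ge2$ and $N\ge3$. The open set $\mathcal O_N$ is nonempty, and its closure contains every density that is not diffuse. In particular, the strictly correlated densities lie in $\partial\mathcal O_N$ and are nowhere dense.*

Since $\mathcal O_N$ is open, it contains finite mixtures of Gaussians. So for every $N\ge3$ there are positive real-analytic counterexamples.

Radial densities are themselves nowhere dense and need separate arguments.

**Theorem C.** *Let $N=3$.*

1. *For every $d\ge2$ there is a radial density $\rho\notin\mathcal M_3$ with $\sqrt\rho\in C_c^\infty$.*
2. *If $d\ge3$, the radial map of [SGS] (the $DDI$ map of [CS]) is not optimal for any continuous, strictly positive radial density.*

**Theorem D.** *Let $d\ge3$ and $N\ge3$, and let $\rho$ be radial. Suppose some optimal plan is concentrated on configurations of pairwise linearly independent vectors. Then there is a Borel map $T$ with $T_\#\rho=\rho$ and $T^N=\mathrm{id}$ such that $(\mathrm{id},T,\dots,T^{N-1})_\#\rho$ is optimal.*

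*For $N=3$, the hypothesis holds for every radial density supported in a shell $\{r_0\le|x|\le(7+2\sqrt7)r_0\}$.*

Thus the thin shells of [CS] do have optimal cyclic maps in $\mathbb R^3$, although the conjectured map fails.

For $N\ge4$ we do not prove that $\mathcal M_N$ itself is nowhere dense. By Theorem B, this would follow if the diffuse densities had empty interior. For $N=3$ there are no diffuse densities (Lemma 2).

### Method

Near every configuration, the Hessian of $C$ supports a branching optimal plan of the kind used in [GKR, O]. The main step is to show that the resulting obstruction survives arbitrary small $L^1$ perturbations. This follows from convergence in measure of the Hessians of the Kantorovich potentials (Section 3). We then insert a small copy of the branching plan into a given density (Section 4). Sections 5 and 6 treat radial densities.

## 2. Preliminaries

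We write $p_i$ for the coordinate projections, $\|\cdot\|$ for the total variation of a measure, and $\oplus u(x)=\sum_iu(x_i)$. A function is *separable* if it has the form $\sum_iu_i(x_i)$. A *tangent direction* of a set $S$ at $x$ is a limit of $(y-x)/|y-x|$ as $y\to x$ in $S\setminus\{x\}$.

We use the following standard facts. In the first two, the cost is bounded together with its first and second derivatives, on $(\mathbb R^d)^N$ or on a product of closed balls.

- **(F1)** Optimal plans exist, and weak limits of optimal plans are optimal for the limiting marginals. Exchanging a coordinate between two points of the support of an optimal plan does not lower their total cost [P1].
- **(F2)** There are bounded potentials $u_i$ with $\sum u_i(x_i)\le\text{cost}$ everywhere and with equality on the support of every optimal plan [K]. Each $u_i$ may be taken to be the infimum of the cost minus the other potentials. It is then Lipschitz and semiconcave, with constants depending only on the bounds for the cost.
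- **(F3)** A semiconcave function $\phi$ has a second-order expansion almost everywhere, with Hessian $P$. Moreover $\Delta\phi\le\operatorname{tr}P$ as distributions.
- **(F4)** Suppose $F\ge0$ near $x$, $F(x)=0$, and $F$ has a second-order expansion at $x$ with Hessian $H$. Then $H\ge0$, and every tangent direction of $\{F=0\}$ at $x$ lies in $\ker H$.

The singularity of $C$ is removed as in [BCD].

**Lemma 1.** *(i) For $\rho\in\mathcal P$ there is a bounded, Lipschitz, semiconcave $u$ with $\oplus u\le C$, such that all optimal plans are supported in the closed set $\Gamma=\{C=\oplus u\}$.*

*(ii) Suppose $\mu_n\to\mu$ weakly and every atom of $\mu$ has mass less than $N^{-2}$. Then weak limits of optimal plans for $\mu_n$ are optimal for $\mu$.*

*Proof.* Suppose all balls of radius $r$ have $\mu$-measure less than $N^{-2}$, and put $\alpha=r/(2N)$. Choose a smooth nonincreasing function $w(t)\le1/t$ that is constant near $0$ and equal to $1/t$ for $t\ge\alpha$. Let $\tilde C=\sum_{i<j}w(|x_i-x_j|)$.

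Let $x$ lie in the support of a $\tilde C$-optimal plan in $\Pi(\mu)$. By a union bound, the support contains a point $y$ with $|x_i-y_j|\ge r$ for all $i,j$. Exchanging $x_i$ and $y_i$ gives
$$w(|x_i-x_j|)\le 2(N-1)/r<1/\alpha\qquad(j\ne i).$$
Hence $\tilde C(x)=C(x)$. Since $\tilde C\le C$, the two costs have the same optimal plans.

For (i), average the $N$ potentials given by (F2) for $\tilde C$. For (ii), one radius $r$ works for $\mu$ and for all $\mu_n$ with $n$ large, so (F1) applies. ∎

At a configuration of distinct points, the mixed derivatives of $C$ are
$$A_{ij}=D_{x_i}D_{x_j}C=|x_i-x_j|^{-3}\,(I-3e_{ij}e_{ij}^{T}),\qquad e_{ij}=\frac{x_i-x_j}{|x_i-x_j|}.$$
Put $M=A_{23}A_{13}^{-1}A_{12}$. Then
$$\det M<0,\qquad\text{and $M$ has a positive eigenvalue.}\tag{1}$$
Indeed, each $A_{ij}$ has negative determinant. For $d=2$ this gives both claims. For $d\ge3$, a nonzero vector orthogonal to $x_2-x_1$ and $x_3-x_1$ is an eigenvector with positive eigenvalue.

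**Lemma 2.** *Let $N=3$, let $u$ and $\Gamma$ be as in Lemma 1, and let $G$ be the set where $u$ has a second-order expansion. For every $a\in G$, the set*
$$Z(a)=\{b\in G:\ (a,b,b')\in\Gamma\text{ for some }b'\in G\}$$
*is Lebesgue null. In particular, by Fubini's theorem, no density is diffuse.*

*Proof.* Let $S=\{(b,b')\in G^2:(a,b,b')\in\Gamma\}$. Fix a point of $S$, and let $H\ge0$ be the Hessian of $C-\oplus u$ at the corresponding triple. By (F4), a tangent direction $(\xi_2,\xi_3)$ of $S$ satisfies $H(0,\xi_2,\xi_3)=0$. The first two block rows give
$$\xi_3=-A_{13}^{-1}A_{12}\xi_2,\qquad (H_{22}-M)\xi_2=0 .$$
Since $\det H_{22}\ge0>\det M$, these directions lie in a subspace of dimension $d-1$.

So for each $s\in S$ there are a rational $(d-1)$-plane, with orthogonal projection $q$, and an integer $m$, such that $|s'-s|\le2|q(s'-s)|$ for all $s'\in S$ with $|s'-s|<1/m$. Hence $S$ is covered by countably many Lipschitz graphs of dimension $d-1$, and its projection $Z(a)$ is null. ∎

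Dimension bounds of this kind go back to [P1]; see also [BF].

## 3. A stable obstruction near every configuration

Fix a configuration $z=(z_1,\dots,z_N)$ of distinct points. Let $A$ be the symmetric block matrix with off-diagonal blocks $A_{ij}(z)$ and zero diagonal blocks.

### 3.1 The model

**Lemma 3.** *There is $v\in(\mathbb R^d)^N$ such that $J=\{i:v_i\ne0\}$ contains $2$ but not $1$, and:*

*(a) $(Av)_k=0$ for every $k\notin J$;*

*(b) $\operatorname{cut}(S):=\sum_{i\in S,\ j\in J\setminus S}v_i\cdot A_{ij}v_j<0$ whenever $\emptyset\ne S\subsetneq J$.*

*Proof.* Consider the vectors $v$ satisfying $2\in J$, $1\notin J$, $(Av)_1=0$ and (b). One exists: by (1), choose $v_2$ with $v_2\cdot Mv_2>0$, put $v_3=-A_{13}^{-1}A_{12}v_2$, and let the other entries vanish.

Take such a vector with $J$ maximal, and suppose $(Av)_k\neq0$ for some $k\notin J$. For small $t>0$, set $v_k=-t(Av)_k$ and replace $v_2$ by $v_2-A_{12}^{-1}A_{1k}v_k$. This preserves $(Av)_1=0$. The cut separating $k$ from $J$ equals $-t|(Av)_k|^2+O(t^2)<0$. Every other cut is within $O(t)$ of an old one. This contradicts maximality. ∎

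**Lemma 4.** *There is a symmetric matrix $H\ge0$ with the same off-diagonal blocks as $A$ and with kernel $\{(L_1\xi,\dots,L_N\xi):\xi\in\mathbb R^d\}$, where all the $L_i$ are invertible.*

*Proof.* Separate the first block row and column, and for large $\Lambda$ put
$$A=\begin{pmatrix}0&b^T\\ b&A'\end{pmatrix},\qquad E=A'+\Lambda I>0,\qquad H=\begin{pmatrix}b^TE^{-1}b&b^T\\ b&E\end{pmatrix}.$$
Then $H\ge0$, with kernel $\{(\xi,-E^{-1}b\xi)\}$. As $\Lambda\to\infty$, the matrix $\Lambda E^{-1}b$ tends to $b$, whose blocks are invertible. ∎

We use the coordinates $x_i=z_i+hL_iy_i$, where $h>0$ is small. With $L=\operatorname{diag}(L_i)$, replace $A,H,v$ by $L^TAL,\ L^THL,\ L^{-1}v$. Properties (a) and (b) are preserved. The kernel of $H$ is now the range of $\iota:\xi\mapsto(\xi,\dots,\xi)$.

Put $Q(y)=\frac12y\cdot Hy$. By Taylor's formula,
$$h^{-2}C(z+hLy)=Q_h(y)+\text{a separable function},\qquad Q_h\to Q\text{ in }C^2_{\rm loc}\text{ as }h\to0.\tag{2}$$

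Let $B\subset\mathbb R^d$ be the open ball of volume one centred at $0$. Set $\theta=2^{-d}/(2N)$ and
$$\pi=(1-\theta)\,\iota_\#1_B+\theta\,(\iota+v)_\#1_B .$$
The marginals of $\pi$ are
$$f_i=1_B\quad(i\notin J),\qquad f_i=(1-\theta)1_B+\theta1_{B+v_i}\quad(i\in J).$$

**Lemma 5.** *After $v$ is multiplied by a large constant, $\pi$ is the unique minimizer of $\int Q$ with marginals $f_1,\dots,f_N$.*

*Proof.* We may assume that $\bar B$ and $\bar B+v_i$ are disjoint for $i\in J$. For $S\subset J$, let a superscript $S$ mean that the entries outside $S$ are set to zero. Each point of $\prod\operatorname{supp}f_i$ is uniquely of the form $y=\xi+v^S$ with $\xi\in\bar B^N$ and $S\subset J$.

On this product, the functions $\xi^S\cdot Av$, $\ v^S\cdot Av$, $\ y\cdot(H-A)y$ and $\xi\cdot(H-A)\xi$ are separable. Therefore $Q(y)$ differs by a separable function from
$$Q(\xi)+\big(\xi\cdot Av^S-\xi^S\cdot Av\big)-\tfrac12\operatorname{cut}(S).$$
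The last two terms vanish if $S=\emptyset$, and by (a) also if $S=J$. For any other $S$, the middle term is linear in $v$, while the last is positive and quadratic in $v$. Their sum is thus positive once $v$ is scaled up.

The expression is then nonnegative, and it vanishes exactly on the two sheets $\iota\bar B$ and $\iota\bar B+v$. A plan on these sheets is determined by its second marginal. ∎

Fix such a $v$, and a closed ball $K$ whose interior contains every $\operatorname{supp}f_i$.

### 3.2 Stability

**Proposition 6.** *There is $\delta>0$ for which no cost $\tilde Q$ and nonnegative measures $\pi^1,\dots,\pi^N$ on $K^N$ satisfy all of the following:*

1. *$\|\tilde Q-Q\|_{C^2(K^N)}\le\delta$;*
2. *$\tilde\pi=\sum_i\pi^i$ minimizes $\int\tilde Q$ among the measures with the same marginals;*
3. *each $\pi^i$ is concentrated on a Borel graph over the $i$-th variable;*
4. *$\|(p_i)_\#\tilde\pi-f_i\|\le\delta$ and $\|(p_i)_\#\pi^i-f_i/N\|\le\delta$ for all $i$.*

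*Proof.* Suppose that $Q_n$ and $\pi_n=\sum_i\pi_n^i$ satisfy these conditions with $\delta_n\to0$. Let $\mu_{n,i}=(p_i)_\#\pi_n$, and multiply all the measures by
$$\prod_i\frac{d(\mu_{n,i}\wedge f_i)}{d\mu_{n,i}}(y_i).$$
This removes mass at most $N\delta_n$. It preserves optimality, because a submeasure of an optimal plan is optimal for its own marginals. So, after enlarging $\delta_n$, we may assume
$$(p_i)_\#\pi_n\le f_i.\tag{3}$$

*Step 1: the limiting potentials are affine.* Let $\phi_{n,i}$ be potentials as in (F2). The function $F_n=Q_n-\sum_i\phi_{n,i}(y_i)$ is nonnegative and vanishes on $\operatorname{supp}\pi_n$. Normalize the additive constants and pass to a subsequence, so that $\phi_{n,i}\to\phi_i$ uniformly and $\pi_n$ converges weakly.

The limit plan is concentrated on the zero set of $Q-\sum\phi_i\ge0$. It is therefore optimal, and it equals $\pi$ by Lemma 5.

At $\pi$-almost every $y$ we have $\nabla\phi_i(y_i)=(Hy)_i$. The right side is constant on each sheet. Hence $\phi_i$ is affine on each ball of $\{f_i>0\}$.

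*Step 2: the Hessians converge in measure.* Let $P_{n,i}$ be the almost everywhere Hessian of $\phi_{n,i}$. There is a constant $\Lambda>0$ with $P_{n,i}\le\Lambda I$ for all $n$ and $i$. By (3) and (F4),
$$H_n(y):=D^2Q_n(y)-\operatorname{diag}\big(P_{n,i}(y_i)\big)\ge0\qquad\pi_n\text{-a.e.}$$
Since $H\iota=0$,
$$0\le t_n:=\operatorname{tr}(\iota^TH_n\iota)=-\sum_i\operatorname{tr}P_{n,i}(y_i)+O(\delta_n).\tag{4}$$

Given $\varepsilon>0$, choose $\chi_i\in C_c^\infty(\{f_i>0\})$ with $0\le\chi_i\le1$ and $\int(1-\chi_i)f_i\le\varepsilon$. Put $\chi(y)=\prod_i\chi_i(y_i)$. The function $d\Lambda-\operatorname{tr}P_{n,i}$ is nonnegative, so (3) and (F3) give
$$\int\chi\,(d\Lambda-\operatorname{tr}P_{n,i})\,d\pi_n\le\int\chi_if_i\,(d\Lambda-\operatorname{tr}P_{n,i})\,dy_i\le d\Lambda-\int\phi_{n,i}\,\Delta(\chi_if_i)\,dy_i .$$
The last integral tends to zero by Step 1. Also $\int(1-\chi)\,d\pi_n\le N\varepsilon$, and the mass of $\pi_n$ tends to one. Summing over $i$ yields
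$$\limsup_n\int\min(t_n,1)\,d\pi_n\le(N^2d\Lambda+N)\,\varepsilon .$$
Thus $t_n\to0$ in $\pi_n$-measure.

On $\{t_n\le1\}$ the matrices $P_{n,i}$ are uniformly bounded: they are bounded above, and (4) bounds the sum of their traces below. Since $H_n\ge0$, we have $|H_n\iota|^2\le\|H_n\|\,t_n$. The $i$-th block of $H_n\iota$ is $-P_{n,i}+O(\delta_n)$. It follows that
$$H_n\to H\quad\text{in $\pi_n$-measure.}\tag{5}$$

*Step 3: comparison of volumes.* Let $X=\{y:y_2\in B+v_2\}$. By (3) and the weak convergence $\pi_n\to\pi$, we have $\pi_n(X)\to\theta$. Likewise, for $i\in J$, the symmetric difference of $X$ and $\{y_i\in B+v_i\}$ has $\pi_n$-mass tending to zero. So $\pi_n^i(X)\to\theta/N$ for $i\in J$, by condition 4. Since $|J|<N$, some $k\notin J$ satisfies
$$\limsup_n\pi^k_n(X)\ge\theta/N.\tag{6}$$

Choose $\kappa>0$ so that $|\zeta_2|<2|\zeta_k|$ for every nonzero $\zeta$ in the kernel of a matrix within distance $\kappa$ of $H$. This is possible because $\ker H$ is the range of $\iota$.

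By (5) there are compact sets $Y_n\subset X$ with $\pi_n^k(X\setminus Y_n)\to0$ and with the following properties. The set $Y_n$ lies in the graph carrying $\pi_n^k$ and in $\prod_i\{f_i>0\}$. At each of its points, $F_n$ vanishes and has a second-order expansion with $\|H_n-H\|\le\kappa$.

The projection $p_k$ is a homeomorphism of $Y_n$ onto its image. By (F4), the map $p_2\circ p_k^{-1}$ has pointwise Lipschitz constant less than $2$ everywhere on $p_k(Y_n)$. Its domain therefore splits into countably many Borel sets on which it is $2$-Lipschitz, and so
$$|p_2(Y_n)|\le2^d\,|p_k(Y_n)|.$$
Using the graph property, condition 4 and (3), we obtain
$$\frac{|p_k(Y_n)|}N-\delta_n\le\pi_n^k(Y_n)\le\pi_n(Y_n)\le\theta\,|p_2(Y_n)|\le\frac{|p_k(Y_n)|}{2N}.$$
Hence $\pi_n^k(Y_n)\le\delta_n$, which contradicts (6). ∎

### 3.3 Return to the Coulomb problem

Define
$$K_i^h=z_i+hL_iK,\qquad K^h=\bigcup_iK_i^h,\qquad \omega^h=\frac1N\sum_i(z_i+hL_i\,\cdot)_\#f_i .$$
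Then $\omega^h$ is a bounded probability density supported in the interior of $K^h$. For small $h$ the sets $K_i^h$ are disjoint. Let $\mathcal C^h$ be the set of configurations with exactly one point in each $K_i^h$.

**Corollary 7.** *There are $h_0,\delta_0>0$, depending only on $z$, with the following property. Let $h<h_0$ and $\varepsilon>0$, and let $\gamma$ be an optimal plan for some $\rho\in\mathcal P$. If*
$$\int_{K^h}|\rho-\varepsilon\omega^h|\le\delta_0\varepsilon\qquad\text{and}\qquad\gamma(\mathcal C^h)\ge(1-\delta_0)\varepsilon,$$
*then $\gamma$ is not a Monge plan.*

*Proof.* Suppose it is. Restrict $\gamma/\varepsilon$ to $\mathcal C^h$, reorder each configuration so that its $i$-th point lies in $K_i^h$, and pass to the coordinates $y$. Call the resulting measure $\tilde\pi$. Let $\pi^i$ be the part coming from $\{x_1\in K_i^h\}$. It is concentrated on a graph over $y_i$.

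The measure $\tilde\pi$ is optimal for $Q_h$. Indeed, by (2), a better competitor could be symmetrized and substituted into the symmetrization of $\gamma$.

Let $g_i$ be the measure $(N/\varepsilon)\rho|_{K_i^h}$ in the coordinate $y_i$. Then
$$\sum_i\|g_i-f_i\|\le N\delta_0,\qquad (p_i)_\#\tilde\pi\le g_i,\qquad (p_i)_\#\pi^i\le g_i/N,\qquad\|\tilde\pi\|\ge1-\delta_0 .$$
Comparing total masses gives
$$\|g_i-(p_i)_\#\tilde\pi\|\le(N+1)\delta_0,\qquad\sum_i\|g_i/N-(p_i)_\#\pi^i\|\le2\delta_0 .$$
For small $\delta_0$ and $h_0$, this contradicts Proposition 6. ∎

## 4. Proofs of Theorems A and B

### Proof of Theorem A

Let $\gamma$ be a symmetric optimal plan for $\rho$, and use the notation of Lemma 2. Choose $z\in\Gamma\cap G^3$. There is a compact set
$$D\subset G\setminus\bigcup_{i=1}^3\big(\{z_i\}\cup Z(z_i)\big)$$
with $\rho(D)$ as close to one as we like. Let $\gamma'$ be the normalized restriction of $\gamma$ to $D^3$, and let $\rho'$ be its marginal. Choose $D$ so that $\rho'\le(1+\eta)\rho$ and $\|\rho'-\rho\|_1<\eta/2$.

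By the choice of $D$, every triple of $\Gamma$ with entries in $D\cup\{z_1,z_2,z_3\}$ either lies in $D^3$ or is a permutation of $z$. By compactness there is $\beta>0$ such that, for all small $h$, the sets $K^h$ and $D$ are disjoint and
$$C-\oplus u\ge\beta\quad\text{on }(D\cup K^h)^3\setminus(D^3\cup\mathcal C^h).\tag{7}$$
Fix such an $h<h_0$, small enough that also $C-\oplus u\le\beta\delta_0/2$ on $\mathcal C^h$. Put
$$\tilde\rho=(1-\varepsilon)\rho'+\varepsilon\omega^h .$$
For small $\varepsilon$, this density satisfies both bounds in the theorem. It remains to show that $\tilde\rho\in\mathcal O_3$.

The symmetrized, rescaled model plan $\gamma''\in\Pi(\omega^h)$ is concentrated on $\mathcal C^h$. The plan $(1-\varepsilon)\gamma'+\varepsilon\gamma''$ has $\int(C-\oplus u)\le\varepsilon\beta\delta_0/2$. So every optimal plan $\tilde\gamma$ for $\tilde\rho$ gives mass at most $\varepsilon\delta_0/2$ to the set in (7). Since $\tilde\gamma(x_1\in K^h)=\varepsilon$ and $\tilde\rho(\partial K^h)=0$,
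$$\tilde\gamma(\operatorname{int}\mathcal C^h)\ge(1-\delta_0/2)\,\varepsilon .$$

Now let $\rho_n\to\tilde\rho$ in $L^1$, and let $\gamma_n$ be any optimal plans for $\rho_n$. Lemma 1(ii) gives $\liminf\gamma_n(\mathcal C^h)\ge(1-\delta_0/2)\varepsilon$. By Corollary 7, $\gamma_n$ is not a Monge plan for large $n$. Hence $\tilde\rho\in\mathcal O_3$. ∎

For the next proofs we need a local construction, which appears for three particles in [O].

**Lemma 8.** *Let $\Psi$ be smooth near $z\in(\mathbb R^m)^N$, with $D_iD_N\Psi(z)$ invertible for $i<N$. Let $U_1+\dots+U_N=\Psi(z)$. For large $\Lambda$ put*
$$u_i(x)=U_i+\nabla_i\Psi(z)\cdot(x-z_i)-\tfrac\Lambda2|x-z_i|^2\qquad(i<N).$$
*Then there is a smooth $u_N$ with $u_N(z_N)=U_N$ such that $\Psi\ge\sum u_i(x_i)$ near $z$. Equality holds exactly on a graph $\{(x,S_2x,\dots,S_Nx)\}$ through $z$, where the $S_i$ are local diffeomorphisms.*

*Proof.* Near $z$, the function $\Psi-\sum_{i<N}u_i$ is strongly convex in $x'=(x_1,\dots,x_{N-1})$, and its $x'$-gradient vanishes at $z$. Let $u_N(x_N)$ be its minimum over $x'$. By the implicit function theorem, the minimizer is a smooth function of $x_N$. The derivative of its $i$-th component at $z_N$ is $-\Lambda^{-1}D_iD_N\Psi(z)+O(\Lambda^{-2})$, which is invertible. ∎

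### Proof of Theorem B

Let $\rho$ be a density that is not diffuse. Let $\gamma$ be an optimal plan, let $\Gamma$ be as in Lemma 1, and fix $0<\varepsilon<1/N$.

*Step 1: atoms that stay together.* For $z\in\operatorname{supp}\gamma$ put
$$\mu_z=(1-\varepsilon)\rho+\frac\varepsilon N\sum_i\delta_{z_i}.$$
The plan $\gamma_z^0=(1-\varepsilon)\gamma+\varepsilon\operatorname{Sym}\delta_z$ belongs to $\Pi(\mu_z)$ and is concentrated on $\Gamma$. So the optimal plans for $\mu_z$ are exactly the elements of $\Pi(\mu_z)$ concentrated on $\Gamma$.

Call $z$ *bad* if some symmetric optimal plan for $\mu_z$ charges the set
$$W_z=\big\{x:\ x_1\in\{z_1,\dots,z_N\},\ x_2\notin\{z_1,\dots,z_N\}\big\}.$$
The pairs consisting of $z$ and such a plan form a Borel set. By the Jankov–von Neumann selection theorem, the bad set is universally measurable, and we may choose such a plan $\gamma_z$ for bad $z$ in a universally measurable way. For the other $z$ put $\gamma_z=\gamma^0_z$.

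The average $\bar\gamma=\int\gamma_z\,d\gamma(z)$ belongs to $\Pi(\rho)$ and is concentrated on $\Gamma$, so it is optimal. The marginal constraint gives
$$(p_1,p_2)_\#(\gamma_z|_{W_z})\le\sum_i\delta_{z_i}\otimes\rho .$$
The average of the left side is thus at most $N\rho\otimes\rho$. It is also at most the singular measure $(p_1,p_2)_\#\bar\gamma$. It therefore vanishes, and $\gamma$-almost no $z$ is bad.

Fix a $z$ that is not bad. Configurations with a repeated point have infinite cost. Hence every optimal plan for $\mu_z$, as one sees by symmetrizing it, gives mass exactly $\varepsilon$ to the permutations of $z$.

*Step 2: spreading the atoms.* We claim that $\rho^h=(1-\varepsilon)\rho+\varepsilon\omega^h$ lies in $\mathcal O_N$ for all small $h$. Otherwise there are $h_n\to0$ and densities $\rho_n$ with optimal Monge plans $\gamma_n$, such that $\|\rho_n-\rho^{h_n}\|_1\to0$. Then $\rho_n\to\mu_z$ weakly. By Lemma 1(ii), every limit point of $\gamma_n$ is optimal for $\mu_z$.

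Fix a small $r>0$. The configurations with one point in each ball $B(z_i,r)$ form an open set, so they have $\gamma_n$-mass at least $\varepsilon-o(1)$. Those among them that are not in $\mathcal C^{h_n}$ have mass at most $N\rho\big(\bigcup_iB(z_i,r)\big)+o(1)$. Letting $r\to0$ gives $\liminf\gamma_n(\mathcal C^{h_n})\ge\varepsilon$. Also $\int_{K^{h_n}}|\rho_n-\varepsilon\omega^{h_n}|\to0$. This contradicts Corollary 7.

Since $\|\rho^h-\rho\|_1\le2\varepsilon$ and $\varepsilon$ is arbitrary, $\rho\in\overline{\mathcal O_N}$.

*Step 3: some density is not diffuse.* Apply Lemma 8 to $C$ at any configuration $z$ of distinct points, and let $u=u_i$ on $B(z_i,r)$. For small $r$, a configuration with two points in the same ball has $C\ge1/(2r)>\oplus u$.

Take a density $\nu$ supported sufficiently near $z_1$, and put $\rho=\frac1N\sum_i(S_i)_\#\nu$, where $S_1=\mathrm{id}$. The symmetrized graph plan attains the lower bound $N\int u\,d\rho$. So every optimal plan is concentrated on the permutations of the graph, and $\rho$ is not diffuse. By Step 2, $\mathcal O_N\ne\emptyset$. ∎

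## 5. Radial densities: nonexistence

In this section $N=3$. The reduced cost is
$$c(r_1,r_2,r_3)=\min\{C(x):|x_i|=r_i\}.$$
At a minimizer the force on each particle is radial, so the three vectors are linearly dependent. Hence $c$ does not depend on $d\ge2$.

By [CS, Lemma 3.1 and its proof], $c$ is smooth near $(1,1,1)$, and
$$c(1+s_1,1+s_2,1+s_3)=\sum_iq(s_i)+\frac{\sqrt3}{10}(s_1+s_2+s_3)^2+O(|s|^3),\tag{8}$$
where $q(s)=(1-s+s^2/10)/\sqrt3$.

The following collinearity condition is known from [CS, BDK]. We give a short proof.

**Lemma 9.** *Let $0<a<a'$, $b>0$ and $|e|=1$. If*
$$b(a'-a)^3\ge a(b+a')^3+a'(a+b)^3,\tag{9}$$
*then $(ae,-be,a'e)$ is the unique minimizer with these radii, up to rotation.*

*Conversely, let $d\ge3$. A minimizer with positive radii and two linearly dependent vectors has this form up to ordering, satisfies (9), and has $a'/a>7+2\sqrt7$.*

*Proof.* At fixed radii, $C(y)$ is a strictly convex function of the three products $y_i\cdot y_j$. Given a configuration $x$ of distinct points, put $m_k=|x_i-x_j|^3$ for $\{i,j,k\}=\{1,2,3\}$. The partial derivatives at $x$ are $m_im_j/(m_1m_2m_3)$. So the linearization at $x$ is a positive multiple of $|\sum m_iy_i|^2$, plus a constant.

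Hence, if $x$ minimizes $|\sum m_iy_i|$, then it minimizes $C$, and every minimizer has the same Gram matrix. For $d\ge3$ the admissible Gram matrices form a convex set, so a minimizer $x$ of $C$ also minimizes $|\sum m_iy_i|$.

A configuration $x$ on a line through $0$ minimizes $|\sum m_iy_i|$ exactly when one vector $m_kx_k$ is opposite to the other two and at least as long as their sum. This is condition (9). If two vectors of a minimizer lie on a line through $0$, so does the third, because the forces are radial.

Finally, the difference of the two sides of (9) is
$$(b+a')\big[ba'(a'-b)-a(b^2+5ba'+a'^2)-a^3\big].$$
Thus (9) forces $t=a'/b>1$ and
$$\frac{a'}a>\frac{1+5t+t^2}{t-1}=7+(t-1)+\frac7{t-1}\ge7+2\sqrt7.\qquad∎$$

### Proof of Theorem C(1)

We construct a shell whose electrons belong to two kinds of optimal triples, one nearly equilateral and one collinear.

*Step 1: three radii.* For large $R$, define $p$ by $(1+p)^{-2}+(1+R)^{-2}=3^{-1/2}$. As $R\to\infty$, $p$ tends to $3^{1/4}-1=0.3160\ldots$. Condition (9) then holds strictly for $(a,b,a')=(p,1,R)$. So near $(1,p,R)$ the minimizers are collinear, and
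$$c(r_1,r_2,r_3)=\frac1{r_1+r_2}+\frac1{r_1+r_3}+\frac1{r_3-r_2}.\tag{10}$$
In particular $\partial_1c(1,p,R)=-3^{-1/2}=\partial_1c(1,1,1)$.

Put $U(1)=3^{-1/2}$, $U(p)=0.85$ and $U(R)=c(1,p,R)-U(1)-U(p)$. Then $U(R)\to-0.6675\ldots$. We have $c=\oplus U$ at $(1,1,1)$ and at $(1,p,R)$. For the other triples we use $c\ge\sum_{i<j}(r_i+r_j)^{-1}$. The limits as $R\to\infty$ satisfy:

| triple | $ppp$ | $pp1$ | $ppR$ | $p11$ | $11R$ | at least two $R$'s |
|---|---|---|---|---|---|---|
| $c\ge$ | 4.7 | 3.1 | 1.5 | 2.019 | 0.5 | 0 |
| $\oplus U\le$ | 2.55 | 2.28 | 1.04 | 2.005 | 0.488 | −0.48 |

Fix $R$ so large that $c>\oplus U$ on all these triples and $p<1/3$.

*Step 2: five radii.* For small $t>0$, replace the radius $1$ by
$$Y=(y_1,y_2,y_3)=(1+t,\ 1+2t,\ 1-3t).$$
Put $U(y_i)=q(y_i-1)+\kappa$, where $\kappa=O(t^3)$ is chosen so that $c=\oplus U$ at $Y$. Three numbers from $\{1,2,-3\}$ sum to zero only if they are distinct. By (8), $c>\oplus U$ on every triple of $y_i$'s with a repetition.

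By (10) we can choose $p_t=p+O(t)$ so that $X=(y_1,p_t,R)$ satisfies
$$\partial_1c(X)=\partial_1c(Y)=q'(t)+O(t^2).\tag{11}$$
Put $U(p_t)=0.85$, and change $U(R)$ by $O(t)$ so that $c=\oplus U$ at $X$. For $j=2,3$, the value of $c-\oplus U$ at $(y_j,p_t,R)$ is
$$\tfrac12\big(\partial_1^2c(1,p,R)-q''\big)(y_j-y_1)^2+O(t^3).$$
This is positive for small $t$, since $\partial_1^2c\ge2(1+p)^{-3}>q''$. All the other inequalities stay strict by continuity.

Thus $c\ge\oplus U$ on the five radii, with equality only at the permutations of $X$ and $Y$.

*Step 3: the density.* Apply Lemma 8 to $c$ at $X$ and at $Y$, with the values $U$ and the same $\Lambda$. The mixed derivatives are nonzero by (8) and (10). By (11), the two functions $u_1$ coincide.

We obtain a function $u$ on five small disjoint intervals with $c\ge\oplus u$. Equality holds exactly on the permutations of two curves,
$$(r,\alpha(r),\beta(r))\text{ through }X,\qquad(r,\tilde\alpha(r),\tilde\beta(r))\text{ through }Y,$$
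whose components are local diffeomorphisms.

Let $\nu$ be a probability density supported sufficiently near $y_1$, with $\sqrt\nu$ smooth. Let $\rho$ be the radial density under which $|x|$ has law
$$\tfrac13\nu+\tfrac19(\alpha_\#\nu+\beta_\#\nu)+\tfrac29(\tilde\alpha_\#\nu+\tilde\beta_\#\nu).$$
Then $\sqrt\rho\in C_c^\infty$.

Sample $r$ from $\nu$, and choose the first curve with probability $1/3$ and the second with probability $2/3$. Take a minimizing configuration with these radii, then rotate and permute it at random. This gives a plan in $\Pi(\rho)$ on which $C(x)=\sum u(|x_i|)$. Hence every optimal plan is concentrated on angular minimizers whose radii lie on the two curves, up to ordering.

*Step 4: there is no map.* Let $I_1,I_p,I_R\subset\mathbb R^d$ be the shells around the radii $y_1,p_t,R$. By Lemma 9, a triple on the first curve is collinear. If $x$ is its point in $I_1$, then its point in $I_p$ is $\hat\alpha(x)=-\alpha(|x|)\,x/|x|$.

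Suppose that $(T_2,T_3)$ is optimal. Let $E$ be the set of $x\in I_1$ for which $(x,T_2x,T_3x)$ is a collinear triple on the first curve. Then
$$\rho(E)\le\rho\big(T_2^{-1}\hat\alpha(E)\big)+\rho\big(T_3^{-1}\hat\alpha(E)\big)=2\rho(\hat\alpha(E))=\tfrac23\rho(E),$$
so $\rho(E)=0$. Counted by their first coordinate, the triples on the first curve therefore have mass $\rho(I_p)+\rho(I_R)=2/9$.

On the other hand, each of these triples has exactly one point in $I_p$, and no other triple has any. So their mass is $3\rho(I_p)=1/3$, a contradiction. ∎

The same count shows that the reduced one-dimensional problem studied in [CS] has no optimal Monge plan for this density.

### Proof of Theorem C(2)

Scale so that $\rho(|x|<1)=2/3$. For small $r$, the $DDI$ plan contains the triple $(r,b,b')$ determined by $b<1<b'$ and
$$\rho(b<|x|<1)=\rho(1<|x|<b')=\rho(|x|<r).$$
Since $d\ge3$ and $\rho$ is continuous and positive, $b'-b=O(r^3)$. These triples converge to $(0,1,1)$. If the plan were optimal, exchanging third coordinates with this limit would give
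$$\int_1^{b'}\big[\partial_3c(r,b,s)-\partial_3c(0,1,s)\big]\,ds\le0.\tag{12}$$

Near $(0,1,1)$, the function $c$ is a minimum of uniformly smooth functions, so it is semiconcave. It is also convex in the squared radii, being a partial minimum of a convex function of the Gram matrix. Hence it is $C^{1,1}$ in its last two variables, uniformly in $r$. The integrand in (12) is therefore $\partial_3c(r,1,1)+\frac54+O(r^3)$.

The function $\phi(r)=c(r,1,1)$ is convex in $r^2$, and $\phi(1)=\sqrt3<\frac52=\phi(0)$. So $\phi$ decreases near $0$. By homogeneity, $c(r,s,s)=\phi(r/s)/s\ge\phi(r)/s$ for $s\ge1$. Differentiate at $s=1$, and bound $\phi$ using the configuration $(re_1,e_2,-e_2)$:
$$2\,\partial_3c(r,1,1)\ge-\phi(r)\ge-\frac12-\frac2{\sqrt{1+r^2}}=-\frac52+r^2+O(r^4).$$
The integrand in (12) is thus at least $r^2/2+O(r^3)>0$, a contradiction. ∎

## 6. Radial densities: existence

For a radial density, optimal plans are concentrated on angular minimizers. Otherwise we could lower the cost by replacing each configuration with a randomly rotated minimizer having the same radii. The last assertion of Theorem D therefore follows from Lemma 9.

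We prove the main assertion by adding oscillations in the rotation variable and applying Baire's theorem, in the manner of convex integration [DS].

Let $\mathbb G=SO(d)$ and $\mathbb S=S^{d-1}$, with their invariant probability measures. Write $\hat x=x/|x|$. Let $\Sigma$ be the open set of configurations of pairwise linearly independent vectors.

For $s\in\Sigma$ and $F\in C(\mathbb G)$, let $E_j^sF(\omega)$ be the mean of $F$ over $\{g:g\hat s_j=\omega\}$. The operator $E^s_j:C(\mathbb G)\to C(\mathbb S)$ is a contraction that commutes with left translations. Put
$$h_n(\omega)=\cos\big(n(\omega_1^2+\omega_2)\big).$$

**Lemma 10.** *Let $\Sigma'\subset\Sigma$ and $\mathcal F\subset C(\mathbb G)$ be compact. The following statements hold uniformly for $s\in\Sigma'$ and $F,F_1,\dots,F_N\in\mathcal F$.*

*(i) For $i\ne j$, $E_j^s[F(g)h_n(g\hat s_i)]\to0$ in $C(\mathbb S)$. In particular $\int F(g)h_n(g\hat s_i)\,dg\to0$.*

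*(ii) Let $w_n(g)=\sum_iF_i(g)h_n(g\hat s_i)$. There are $\tilde w_n\in C(\mathbb G)$, Borel in $(s,F_1,\dots,F_N)$, with $\|\tilde w_n-w_n\|_\infty\to0$ and*
$$E_j^s\tilde w_n=(I-P)\big(h_nE_j^sF_j\big)\quad\text{for all }j.\tag{13}$$
*Here $P$ is the projection onto the spherical harmonics of degree at most some $\ell_0$, which depends only on $\Sigma'$.*

*Proof.* (i) If $\omega_1^2+\omega_2$ is constant on a circle, its second Fourier coefficient shows that $\omega_1$ is constant there, and hence so is $\omega_2$. A $(d-2)$-sphere of positive radius spans an affine hyperplane, and any two of its points lie on a circle inside it. So $\omega_1^2+\omega_2$ is constant on no such sphere.

The mean in question has the form
$$\int_{SO(d-1)}F(g_1kg_2)\cos(n\Phi(k))\,dk,$$
where $g_2\hat s_j=e_d$, $g_1e_d=\omega$, and $\Phi(k)$ is the value of $\omega_1^2+\omega_2$ at $g_1kg_2\hat s_i$. These points fill a $(d-2)$-sphere of positive radius. So $\Phi$ is analytic and nonconstant, and its critical set is null.

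Cut off a neighbourhood of the critical set with small measure, approximate $F$ by a smooth function, and integrate by parts. This gives convergence to zero, locally uniformly in $(s,g_1,g_2,F)$. These parameters range over a compact set.

(ii) For $a\in C(\mathbb S)^N$ we have
$$E_j^s\Big[\sum_ia_i(g\hat s_i)\Big]=a_j+\sum_{i\ne j}R_{\hat s_i\cdot\hat s_j}a_i=:\big((I+\mathcal K_s)a\big)_j ,$$
where $R_t$ averages over $\{\omega':\omega'\cdot\omega=t\}$.

On the space $\mathcal H_\ell$ of harmonics of degree $\ell$, the operator $R_t$ is multiplication by the normalized Gegenbauer polynomial. This multiplier is $O(\ell^{-(d-2)/2})$, locally uniformly in $t\in(-1,1)$ [Sz, Theorem 8.21.8]. The projection onto $\mathcal H_\ell$ has norm at most $(\dim\mathcal H_\ell)^{1/2}=O(\ell^{(d-2)/2})$ on $C(\mathbb S)$. So on $(\ker P)^N$,
$$\|\mathcal K_s^4\|\le\text{const}\cdot\sum_{\ell>\ell_0}\ell^{-3(d-2)/2}\le\tfrac12$$
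for large $\ell_0$. Hence $I+\mathcal K_s$ has a uniformly bounded inverse on that space, given by a Neumann series.

Let $P$ act on $C(\mathbb G)$ by left convolution with $\sum_{\ell\le\ell_0}(\dim\mathcal H_\ell)\chi_\ell$, where $\chi_\ell$ is the character of $\mathcal H_\ell$. Then $E_j^sP=PE_j^s$, and $Pw_n\to0$ uniformly by (i). Also by (i),
$$E_j^sw_n=h_nE_j^sF_j+e_j\quad\text{with }e_j\to0\text{ uniformly}.$$
Put $a=(I+\mathcal K_s)^{-1}(I-P)e$ and $\tilde w_n=(I-P)w_n-\sum_ia_i(g\hat s_i)$. These functions have the required properties. ∎

### Proof of Theorem D

Let $\gamma$ be an optimal plan concentrated on $\Sigma$. On $\Omega=\mathbb Z_N\times\Sigma\times\mathbb G$ define
$$X(i,s,g)=gs_i,\qquad \tau(i,s,g)=(i+1,s,g),\qquad m=\text{uniform}\otimes\gamma\otimes dg .$$

Let $\mathcal A$ be the set of measures $\sigma=f(s,g)\,m$ with $X_\#\sigma=\rho$, where $f$ is Borel and each $f(s,\cdot)$ is continuous, strictly positive and of integral one. Since $\rho$ is radial, $m\in\mathcal A$. The weak closure $\overline{\mathcal A}$ is compact and metrizable. Its elements are $\tau$-invariant, have $\Sigma$-marginal $\gamma$, and satisfy $X_\#\sigma=\rho$.

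For a continuous $\varphi:\Omega\to[-1,1]$, consider the conditional variance
$$V(\sigma)=\inf_{\psi\in C_b(\mathbb R^d)}\int(\varphi-\psi\circ X)^2\,d\sigma .$$
It is upper semicontinuous in $\sigma$. The infimum is unchanged if bounded Borel functions $\psi$ are allowed.

**Claim.** *Every $\sigma\in\mathcal A$ is the limit of a sequence $\sigma_n\in\mathcal A$ with*
$$\limsup_n V(\sigma_n)\le V(\sigma)-\big(V(\sigma)/16N\big)^2.$$

Write $\sigma=fm$ and assume $V(\sigma)>0$. By Lusin's theorem, choose a compact $\Sigma'\subset\Sigma$ with $\gamma(\Sigma\setminus\Sigma')\le V(\sigma)/8$ on which $s\mapsto f(s,\cdot)\in C(\mathbb G)$ is continuous. The restriction $\sigma'$ of $\sigma$ to $\{s\in\Sigma'\}$ satisfies $V(\sigma')\ge V(\sigma)/2$.

Let $\kappa_r$ be the conditional law of $(i,s)\in\mathbb Z_N\times\Sigma'$ given $|s_i|=r$. The conditional expectation of $\varphi$ given $X$, under $\sigma'$, is
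$$\bar\varphi(r\omega)=\frac{\int E_i^s[f(s,\cdot)\varphi(i,s,\cdot)](\omega)\,d\kappa_r(i,s)}{\int E_i^s[f(s,\cdot)](\omega)\,d\kappa_r(i,s)}.$$
Since $f$ is continuous and bounded below on $\Sigma'\times\mathbb G$, the functions $\bar\varphi(r\,\cdot)$ are equicontinuous. Hence the functions
$$F_i^s(g)=f(s,g)\big(\varphi(i,s,g)-\bar\varphi(gs_i)\big),\qquad s\in\Sigma',$$
lie in a compact subset of $C(\mathbb G)$. They satisfy $|F^s_i|\le2f$ and
$$\int E_i^sF_i^s\,d\kappa_r(i,s)=0\quad\text{for almost every }r.\tag{14}$$

Apply Lemma 10(ii) to these functions for each $s\in\Sigma'$, and put $\tilde w_n=0$ for $s\notin\Sigma'$. Define
$$\sigma_n=\Big(f+\frac{\tilde w_n}{4N}\Big)m .$$
The density is positive for large $n$, since $|w_n|\le2Nf$. By (13), $\int\tilde w_n\,dg=0$. By (13) and (14), $\int E_i^s\tilde w_n\,d\kappa_r=0$, which says that $X_\#\sigma_n=\rho$. Thus $\sigma_n\in\mathcal A$, and $\sigma_n\to\sigma$ by Lemma 10(i).

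Since $X_\#\sigma_n=X_\#\sigma$,
$$\int\varphi\,h_n(\hat X)\,d(\sigma_n-\sigma)=\frac1{4N}\int(\varphi-\bar\varphi\circ X)\,h_n(\hat X)\,\tilde w_n\,dm\longrightarrow\frac{V(\sigma')}{8N}=:\lambda .$$
To compute the limit, replace $\tilde w_n$ by $w_n$. The terms with two different indices tend to zero by Lemma 10(i). For the others, use $h_n^2=(1+h_{2n})/2$.

For $\psi\in C_b(\mathbb R^d)$, we also have $\int(\varphi-\psi\circ X)h_n(\hat X)\,d\sigma\to0$. Testing $V(\sigma_n)$ with $\psi(x)+\lambda h_n(\hat x)$ therefore gives
$$\limsup_nV(\sigma_n)\le\int(\varphi-\psi\circ X)^2\,d\sigma-2\lambda^2+\lambda^2 .$$
Taking the infimum over $\psi$ proves the claim.

By the claim, $V$ vanishes at each of its continuity points in $\overline{\mathcal A}$. Since $V$ is upper semicontinuous, these points form a residual set. Apply this to countably many functions $\varphi$ that separate the points of $\Omega$. By Baire's theorem there is $\sigma\in\overline{\mathcal A}$ for which each of them is almost surely a function of $X$.

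So $X$ is injective on a Borel set $\Omega_0$ of full $\sigma$-measure, which we may take $\tau$-invariant. Define $T=X\circ\tau\circ X^{-1}$ on the Borel set $X(\Omega_0)$, and $T=\mathrm{id}$ elsewhere. Then $T$ is Borel, $T^N=\mathrm{id}$ and $T_\#\rho=\rho$. Since $C$ is invariant under rotations and permutations,
$$\int C(x,Tx,\dots,T^{N-1}x)\,d\rho=\int C(gs_i,\dots,gs_{i+N-1})\,d\sigma=\int C\,d\gamma .\qquad∎$$
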